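# An effective local–global principle for real quadratic forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a degree bound for Pfister's local–global principle over the field of rational functions in $n$ real variables. If two non-degenerate symmetric $s\times s$ matrices of polynomials of degree at most $d$ have the same signature at almost all real points, then their $2^n$-fold orthogonal sums are congruent by a matrix of rational functions of degree at most $(2sd)^{\mathrm{poly}(n)}$. The bound is independent of the coefficients, and is polynomial in $s$ and $d$ for fixed $n$.

As applications, we bound the degrees in Pfister's $2^n$ squares theorem and in its matrix version. We also show that in three variables, no such bound exists if eight copies are replaced by four.

**Contents.** 1 Introduction · 2 Approximate signatures · 3 Positive relations · 4 Isometries · 5 Applications

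## 1 Introduction

**1.1.1. Overview.** The *local–global principle* of Pfister [Pf66] is a basic result on quadratic forms. It says that two forms of equal dimension, with equal signatures at all orderings of a field, become isometric after taking sufficiently many copies. Over $\mathbb R(x_1,\dots,x_n)$, it is enough to compare signatures at real points, by the work of Artin [Ar27]. Moreover, $2^n$ copies suffice, by Pfister [Pf67]. See Lam [La05, Chs. VIII, XI].

These proofs say nothing about the size of the isometry. A compactness argument, as in Prestel and Delzell [PD01, Ch. 8], shows that a uniform degree bound exists, but does not supply one.

To our knowledge, explicit bounds have been published only in special cases. For one variable, they follow from Prestel's bound [Pr87] on isotropic vectors. For forms of dimension one, the question is the effective version of Hilbert's seventeenth problem. Hilbert [Hi93] gave a quadratic bound in two variables, improved by Blekherman, Sinn, Smith, and Velasco [BSSV24]. For any $n$, Lombardi, Perrucci, and Roy [LPR20] obtained the bound
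$$2^{2^{2^{d^{4^n}}}},$$
with no restriction on the number of squares. The recent estimates in [HVZ26, TB+26] are of a different kind, since they depend on a positivity margin and hence on the coefficients.

We give a singly exponential bound for forms of every dimension, while keeping Pfister's number of copies.

**1.1.2. The setting.** Let $R$ be a real closed field, and write $x=(x_1,\dots,x_n)$. Let $A,B$ be symmetric $s\times s$ matrices over $R[x]$ of degree at most $d$, with non-zero determinants. Suppose that they have the same signature wherever both are invertible. In Theorem 4.2.5, we find a matrix $U$ over $R(x)$ with
$$U^{\mathsf T}\,(A^{\oplus 2^n})\,U=B^{\oplus 2^n},$$
whose entries have numerators and denominators of degree at most $(2sd)^{\mathrm{poly}(n)}$.

We do not optimize the exponent, and we do not know whether exponential growth in $n$ is necessary. A lower bound linear in $n$ follows from Blekherman, Gouveia, and Pfeiffer [BGP16].

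**1.1.3. Approximate signatures.** A complex point at which many real polynomials are nearly real behaves like an ordering. In §2, we attach signatures to such points, and use trace forms to count real solutions of polynomial systems. A version of Khovanskii's Rolle lemma [Kh91] then removes one variable at a time, at most doubling the degree at each step. Trace forms, the law of inertia, and Thom's lemma are also ingredients of [LPR20].

**1.1.4. Positive relations.** In §3, we turn the absence of nearly positive complex points into a polynomial relation with non-negative coefficients. For one polynomial in one variable, this goes back to Curtiss [Cu18]. Einsiedler and Tuncel [ET01] gave a qualitative criterion for ideals, and our argument uses the idea of lopsidedness from Purbhoo [Pu08]. The outcome is a degree bound for certificates of strict inequalities, Theorem 3.3.2.

**1.1.5. Pfister forms.** The usual proof of the local–global principle passes through forms of dimension exponential in $s$, and then divides by a large power of $2$. Both steps destroy the degree bound. In §4, we attach instead to each sign condition a Pfister form of dimension $2^{n+1}$. We show that this assignment is additive through isometries of small degree, so that a single cancellation finishes the proof. The algebraic tools are quantitative versions of arguments of Pfister [Pf67], Elman and Lam [EL72], and Bröcker [Br74].

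**1.1.6. Applications.** In §5.1, we write a positive semidefinite polynomial as a sum of $2^n$ squares of rational functions of degree $(2d)^{\mathrm{poly}(n)}$, and do the same for matrices. In §5.2, we use a theorem of Benoist [Be18] to show that for $n=3$, halving the number of copies leaves no uniform bound.

**1.1.7. Conventions.**

- We assume $n,s,d\geq1$. Constants in $O(\cdot)$ are absolute, and $\mathrm{poly}(n)$ means $Cn^C$ for an absolute constant $C$.

- Forms are non-degenerate. We write $Nq$ for the orthogonal sum of $N$ copies of $q$, and $\mathbb H=\langle1,-1\rangle$. For elements $a_i$ and a set $I$ of indices, we write $a_I=\prod_{i\in I}a_i$.

- For a field $\Bbbk$, the *height* $h(u)$ of $u\in\Bbbk(x)$ is the larger of the degrees of its numerator and denominator. It extends to algebraic elements as the Weil height [BG06, Ch. 1], and is invariant under conjugation and inversion. A polynomial of degree $e$ in $u_1,\dots,u_m$, with constant coefficients, has height at most $e\sum h(u_i)$.

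- The height of a vector or matrix is the maximum of $1$ and the heights of its entries. By the determinantal formulae, multiplying, inverting, or diagonalizing $r\times r$ matrices increases heights by a factor $(2r)^{O(1)}$.

- We use the bound of Warren [Wa68] and Pollack and Roy [PR93]: $m$ real polynomials of degree at most $e$ in $l$ variables take at most $(O(me))^l$ sign vectors in $\{0,\pm1\}^m$.

## 2 Approximate signatures

### 2.1 Definition

**2.1.1.** Throughout §2, we fix non-zero $g_1,\dots,g_s\in\mathbb R[x]$ of degree at most $d$, which are not simultaneously positive at any real point. Put
$$\Delta=(2^nsd)^n .$$
A number is *moderate* if it is at most $\Delta^{O(1)}$. An element or matrix is moderate if its height and size are. When the word occurs in both the hypothesis and the conclusion of a statement, the exponent in the conclusion depends only on that in the hypothesis. Such statements will be nested only a bounded number of times.

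**2.1.2. Error functions.** Let $\vartheta=1/100$. A polynomial $p\in\mathbb R[x]\setminus\{0\}$ is *nearly real* at $y\in\mathbb C^n$ if $p(y)\neq0$ and $\arg p(y)$ is at distance less than $\vartheta$ from $\pi\mathbb Z$. An *error function* is a function
$$E(y)=\sum_{j=1}^N w_j\cdot\mathbf 1[\,p_j\text{ is not nearly real at }y\,],\qquad w_j\geq0,$$
where $\sum w_j$, the degrees of the $p_j$, and $\log N$ are moderate.

For real functions $X,Y$ on $\mathbb C^n$, write $X\lesssim Y$ if $X\leq Y+E$ for some error function $E$. Write $X\approx Y$ if also $Y\lesssim X$. We may add moderately many such relations. We may also *average* exponentially many of them, since only $\log N$ is required to be moderate.

**2.1.3. Signs.** Let $\Bbbk=\mathbb R(\varepsilon)$, ordered so that $\varepsilon$ is a positive infinitesimal, and let $K=\Bbbk(x)$. For $u\in K^\times$, its *initial coefficient* $u_0\in\mathbb R(x)^\times$ is the first non-zero coefficient of its Laurent expansion in $\varepsilon$. We have $h(u_0)\leq h(u)$.

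Say that $u$ is *tame* at $y$ if the numerator and denominator of $u_0$ are nearly real at $y$. Define a function $\operatorname{sgn}u$ on $\mathbb C^n$ to be the sign of $\operatorname{Re}u_0(y)$ where $u$ is tame, and $0$ elsewhere. For moderate $u,v$, we have $\operatorname{sgn}(uv)\approx\operatorname{sgn}u\cdot\operatorname{sgn}v$.

**2.1.4. Lemma.** *If $\langle a_1,\dots,a_r\rangle\cong\langle c_1,\dots,c_r\rangle$ over $K$, where the forms and the isometry are moderate, then $\sum\operatorname{sgn}a_i\approx\sum\operatorname{sgn}c_i$.*

*Proof.* The case $r=1$ is clear. For $r=2$, we have $c_1=a_1u^2+a_2v^2$ and $c_1c_2=a_1a_2w^2$, with $u,v,w$ moderate. Suppose that the non-zero elements among $a_i,c_i,u,v,w$ are tame at $y$. The second equation shows that the products of the signs agree at $y$. If $a_1,a_2$ have the same sign, then the initial coefficients of the non-zero terms of $c_1$ take values at $y$ in the same open half-plane. They cannot cancel, so $c_1$ has this sign too. Hence the two sums agree at $y$.

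In general, call an ordered basis *regular* if each initial segment spans a non-degenerate subspace. For a moderate regular basis, Gram–Schmidt orthogonalization gives a moderate diagonalization. Swapping two adjacent vectors changes it by an isometry of rank $2$. Replacing the last vector changes it by an isometry of rank $1$.

Let $v_1,\dots,v_r$ be either of the two orthogonal bases, and choose sufficiently general vectors $w_1,\dots,w_r\in\mathbb Q^r$. Replace $v_r$ by $w_r$ and move it to the front by swaps. Then do the same with $v_{r-1}$ and $w_{r-1}$, and so on. Every initial segment that occurs consists of some $w_j$ together with $v_1,\dots,v_i$ for some $i$. It is therefore non-degenerate for general $w_j$. Thus both bases are joined to $w_1,\dots,w_r$ by $O(r^2)$ moderate steps of rank at most $2$. ∎

**2.1.5. Signatures.** For a moderate form $q$ over $K$, define $\sigma(q)=\sum\operatorname{sgn}a_i$ using any moderate diagonalization. By Lemma 2.1.4, this is well-defined up to $\approx$. Up to $\approx$, it is additive, multiplicative, and invariant under moderate isometries. It vanishes on forms having a Lagrangian subspace with a moderate basis.

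### 2.2 Trace forms

**2.2.1.** We now extend signs to finite extensions of $K$. The main point is that the resulting counts of real points are approximately non-negative.

**2.2.2. Transfer.** Call $L=K(\theta)$ *moderate* if $\theta$ and $[L:K]$ are moderate. Traces of moderate elements are moderate. Hence, so are their coordinates in any basis of moderate elements. For moderate $u\in L^\times$, we may therefore put
$$\mu_L([u])=\sigma\big((v,w)\mapsto\operatorname{Tr}_{L/K}(uvw)\big).$$
Extend $\mu_L$ linearly to the group algebra $\mathbb R[L^\times]$. For a product of fields, we sum over the factors.

An element $\xi=\sum c_u[u]$ is *moderate* if the elements $u$, the sum $\sum|c_u|$, and the logarithm of the number of terms are moderate. Write $e_u=\frac12(1+[u])$. A product of moderately many $e_u$, with $u$ moderate, is again moderate.

For moderate $\xi,a,b$ with $c=a+b\neq0$, the standard isometries give
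$$\mu_L(\xi[a^2])\approx\mu_L(\xi),\qquad \mu_L(\xi e_{-1})\approx0,\qquad \mu_L\big(\xi([a]+[b]-[c]-[abc])\big)\approx0.\tag{2.2.2.1}$$

**2.2.3. Derivations.** A *derivation* from $c_1,\dots,c_m\in L^\times$ is a sequence in $L^\times$ beginning with these elements, in which each later term is a square, or the sum or product of two earlier terms. It is moderate if its length and its terms are.

**2.2.4. Lemma.** *If $-1$ occurs in a moderate derivation from $c_1,\dots,c_m$, then $\mu_L(\xi e_{c_1}\cdots e_{c_m})\approx0$ for all moderate $\xi$.*

*Proof.* Let $t_1,\dots,t_l$ be the derivation, and put $\pi_j=e_{t_1}\cdots e_{t_j}$. Modulo squares, each $e_u$ is idempotent, and we have $e_{w^2}=1$ and
$$e_ae_b(1-e_{ab})=0,\qquad e_ae_b(1-e_{c})=\tfrac18(1+[a])([a]+[b]-[c]-[abc]),$$
where $c=a+b$. So (2.2.2.1) gives $\mu_L(\xi\pi_{j-1})\approx\mu_L(\xi\pi_j)$ for $j>m$. Add these relations, and note that $\pi_l$ has the factor $e_{-1}$. ∎

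**2.2.5. Lemma.** *Let $K(\theta)$ be moderate, let $P$ be the minimal polynomial of $\theta$, of degree $D$, and let $\theta'\neq\theta$ be another root. Then $-1$ occurs in a moderate derivation in $K(\theta,\theta')$ from the elements*
$$c_j=P^{(j)}(\theta)\,P^{(j)}(\theta'),\qquad 1\leq j\leq D.$$

This is an algebraic form of Thom's lemma.

*Proof.* The $c_j$ are non-zero since $P$ is irreducible. Put $\eta=\theta'-\theta$. For $0\leq j\leq D$ and $m=D-j$, write
$$P^{(j)}(\theta+t\eta)=\sum_{i=0}^m\beta_{j,i}\binom mi t^i(1-t)^{m-i}.$$
Then $m(\beta_{j,i+1}-\beta_{j,i})=\eta\,\beta_{j+1,i}$, and $\beta_{j,0}\beta_{j,m}=c_j$ for $j\geq1$.

Regard zero as derived. We derive all products $\beta_{j,i}\beta_{j,i'}$ for $j\geq1$, by descending induction on $j$. For $j=D$, the only product is a square. For $j<D$, put $u=\beta_{j,0}$, $v=\beta_{j,m}$, and $w=\beta_{j,i}$. If $u+v=0$, then $-1=c_j/u^2$, and we are done. Otherwise, we use
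$$(w-u)(v-w)=(\eta/m)^2\sum_{a<i\leq b}\beta_{j+1,a}\beta_{j+1,b},$$
$$uw=\big((w-u)(v-w)+uv+w^2\big)\,(u^2+uv)\,(u+v)^{-2}.$$
This derives $u\beta_{j,i}$ for all $i$, and hence $\beta_{j,i}\beta_{j,i'}=(u\beta_{j,i})(u\beta_{j,i'})u^{-2}$.

Finally, $P(\theta)=P(\theta')$ gives $\sum_i\beta_{1,i}=0$. Therefore $-1=\beta_{1,0}^{-2}\sum_{i\geq1}\beta_{1,0}\beta_{1,i}$. We have used $O(D^4)$ steps. Each term is a rational expression of bounded degree in $\eta$ and the $\beta_{j,i}$, so it is moderate. ∎

**2.2.6. Theorem.** *Let $L$ be moderate, and let $\xi$ be a product of moderately many $e_u$, with $u\in L^\times$ moderate. Then $\mu_L(\xi)\gtrsim0$.*

*Proof.* Write $L=K(\theta)$, and use the notation of Lemma 2.2.5. We have $L\otimes_KL=L\times\prod M$, where each $M$ is a field $K(\theta,\theta')$ with $\theta'\neq\theta$. A tensor product of trace forms of $L$ is a trace form of $L\otimes_K L$.

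For $I\subset\{1,\dots,D\}$, put $p_I=\prod_{j\in I}P^{(j)}(\theta)$. Averaging over $I$, we get
$$0\leq 2^{-D}\sum_I\mu_L(\xi[p_I])^2\approx\mu_L(\xi)+\sum_M\mu_M(\xi\xi'\,e_{c_1}\cdots e_{c_D}).$$
Here $\xi'$ is the conjugate of $\xi$ under $\theta\mapsto\theta'$, and we used that $\xi$ is idempotent modulo squares. The last sum is $\approx0$ by Lemmas 2.2.4 and 2.2.5. ∎

### 2.3 Counting points

**2.3.1.** We compare the counts attached to a chain of polynomial systems, ending with systems that do not depend on $x$.

**2.3.2. Systems.** Let $X=(X_1,\dots,X_n)$ be new variables. A *system of level $j$* consists of non-constant polynomials $f_{j+1},\dots,f_n,\gamma_1,\dots,\gamma_t\in\Bbbk[X]$, with $t\leq s$ and $\deg\gamma_i=2d$, such that:

1. Their coefficients, for all monomials up to the respective degrees, are algebraically independent over $\mathbb Q$.
2. The conditions $f_i=0$ and $\gamma_i\geq0$ have no common solution over the real closure of $\Bbbk$.
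3. We have $\sum\deg f_i\leq2d\,(2^{n-j}-1)$.

Its *fibre* is the $K$-scheme
$$Z=\{X_1=x_1,\ \dots,\ X_j=x_j,\ f_{j+1}=\dots=f_n=0\}.$$
By (1), it is finite and reduced, the $\gamma_i$ are invertible on it, and the leading forms of its equations have no common non-trivial zero.

The last property gives $\max|X_i|\leq\max(1,|x_1|,\dots,|x_n|)$ on $Z$, for every absolute value trivial on $\Bbbk$. Indeed, otherwise we could divide by the largest coordinate and pass to the residue field, obtaining such a zero. So the coordinates have height at most $1$. By (3) and Bézout's theorem, $Z$ is a union of moderately many spectra of moderate fields.

The *count* of the system is the function
$$N=\mu_Z(e_{\gamma_1}\cdots e_{\gamma_t}).$$

**2.3.3. Lemma.** *For a system of level $j\geq1$ with count $N$, there are systems of level $j-1$, with counts $N_0,\dots,N_t$, such that*
$$N\lesssim N_0+\tfrac12(N_1+\dots+N_t).$$

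*Proof.* Let $\mathbf f$ be the list of equations of $Z$, with $a=X_j-x_j$ omitted. For a polynomial $u$, let $J_u$ be the Jacobian determinant of $(\mathbf f,u)$ in the variables $X$. Then $J_a\in\Bbbk[X]$ is invertible on $Z$. Put
$$b=J_a+\varepsilon^mB.$$
Here $B\in\mathbb R[X]$ has coefficients algebraically independent over all real numbers used so far. Its degree is $1+\sum\deg f_i$ or $2+\sum\deg f_i$, chosen so that $\deg B+\sum(\deg f_i-1)$ is odd.

Adding the equation $b$ gives a system of level $j-1$, with fibre $Z_0$ and count $N_0$. Turning $\gamma_i$ into an equation gives a system with fibre $Z_i$ and count $N_i$.

Write $\omega=\prod e_{\gamma_i}$. For large $m$, we have
$$\mu_Z([J_ab]\,\omega)\approx\mu_Z([J_a^2]\,\omega)\approx N.\tag{2.3.3.1}$$
To see this, fix a moderate regular basis for each of the finitely many trace forms of $J_a^2\gamma_I$. Replacing $J_a^2$ by $J_ab$ adds $\varepsilon^m$ times a fixed matrix to the Gram matrix. For large $m$, this does not change the initial coefficients of the leading principal minors. Heights do not depend on $m$.

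For $I\subset\{1,\dots,t\}$, consider the complete intersection $Y$ defined by $(\mathbf f,ab\gamma_I)$. It is the disjoint union of $Z$, $Z_0$, and the $Z_i$ for $i\in I$, and it has no points at infinity. Let $\nu$ be the sum of the degrees of its equations, minus $n$. This number is odd.

The Euler–Jacobi formula [GH78, Ch. 5] states that $\sum_{z\in Y}p(z)/J_{ab\gamma_I}(z)=0$ whenever $\deg p<\nu$. So the polynomials of degree less than $\nu/2$ span an isotropic subspace for the trace form of $1/J_{ab\gamma_I}$. The Hilbert function of the complete intersection of the leading forms is symmetric about $\nu/2$. Hence this subspace is Lagrangian, and it has a moderate basis of monomials. Therefore,
$$\mu_Z([J_ab\gamma_I])+\mu_{Z_0}([J_ba\gamma_I])+\sum_{i\in I}\mu_{Z_i}([J_{\gamma_i}ab\gamma_{I\setminus i}])\approx0 .$$

Average over $I$, and use (2.3.3.1). With $\omega_i=\prod_{l\neq i}e_{\gamma_l}$, we get
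$$N\approx-\mu_{Z_0}([J_ba]\,\omega)-\tfrac12\sum_i\mu_{Z_i}([J_{\gamma_i}ab]\,\omega_i).$$
Theorem 2.2.6 gives $-\mu_{Z_0}([u]\omega)\lesssim\mu_{Z_0}(\omega)$ for moderate units $u$, and similarly on each $Z_i$. This proves the lemma. ∎

**2.3.4. Theorem.** *There are moderately many non-zero polynomials $p_1,\dots,p_M\in\mathbb R[x]$, of moderate degree, with the following property. If all $g_i(y)$ are non-zero with $|\arg g_i(y)|<\vartheta$, then some $p_l$ is not nearly real at $y$.*

*Proof.* Choose everywhere positive polynomials $G_i$ of degree $2d$, with coefficients algebraically independent over those of the $g_i$. Small perturbations of $(1+\sum X_l^2)^d$ will do. Then the $\gamma_i=g_i-\varepsilon G_i$ form a system of level $n$. Its count is $\approx\prod\frac12(1+\operatorname{sgn}g_i)$.

Apply Lemma 2.3.3 repeatedly. This uses at most $n(s+1)^n$ of its instances, all with the same moderate bounds, and we add their errors. At level $0$, the trace forms are defined over $\Bbbk$. By Hermite's theorem, the count is then the number of real solutions with all $\gamma_i>0$, which is zero. So there is an error function $E$ with $E(y)\geq1$ at all points $y$ in the statement.

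We finish by sampling, as for $\varepsilon$-nets [HW87]. Write $E$ as in §2.1.2, with $W=\sum w_j\geq1$, and let $e$ bound the degrees. Whether $p_j$ is nearly real at $y$ depends on the sign of $\tan^2\vartheta\,(\operatorname{Re}p_j)^2-(\operatorname{Im}p_j)^2$. So at most $(O(Ne))^{2n}$ subsets occur as the set of $p_j$ that are not nearly real at some point.

Draw $M$ of the $p_j$ independently, with probabilities $w_j/W$. A subset of weight at least $1$ is missed with probability at most $\exp(-M/W)$. Since $\log N$ is moderate, a moderate $M$ suffices to meet all such subsets that occur. ∎

## 3 Positive relations

### 3.1 Dominated polynomials

**3.1.1.** We first convert a pointwise inequality on $\mathbb C^n$ into an identity with small coefficients.

**3.1.2. Lemma.** *Let $q\in\mathbb C[x]$, and let $\mathcal K\subset\mathbb C[x]$ be non-empty and compact, with all degrees at most $e\geq1$. Suppose that $0<\delta<1$ and*
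$$|q(y)|\leq(1-\delta)\max_{u\in\mathcal K}|u(y)|\qquad\text{for all }y\in\mathbb C^n .$$
*Then for some $1\leq k\leq(2ne/\delta)^{O(n)}$, we have $q^k=\sum c_\nu\Pi_\nu$, where $\sum|c_\nu|\leq\frac12$, and each $\Pi_\nu$ is a product of $k$ elements of $\mathcal K\cup\{q\}$.*

*Proof.* We may add $\lambda,\lambda x_1,\dots,\lambda x_n$ to $\mathcal K$, for $\lambda>0$. Indeed, the set of possible right-hand sides is compact, so we can let $\lambda\to0$ afterwards with $k$ fixed.

Let $j$ be large, and put $Q=q^j$. The powers $u^j$, for $u\in\mathcal K$, span a space of dimension $N\leq(je+1)^n$. Choose among them a basis $v_1,\dots,v_N$ with determinant of maximal absolute value. By Cramer's rule, each $u^j$ has coordinates of absolute value at most $1$. Writing $\|\cdot\|$ for the maximum norm, we obtain
$$|Q|\leq N(1-\delta)^j\,\|v\|\quad\text{on }\mathbb C^n.$$

We next find $t_l=\sum_i\xi_{li}v_i$, for $0\leq l\leq n$, with $|\xi_{li}|\leq1$ and
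$$\|t\|\geq\|v\|/L\quad\text{on }\mathbb C^n,\qquad L=(2jeN)^{O(n)}.\tag{3.1.2.1}$$
For $y\in\mathbb C^n$, divide $v(y)$ by its first coordinate of maximal modulus, to get a vector $w$. Sort the points $y$ by the index of this coordinate, and by the integer parts of $L\operatorname{Re}w_i$ and $L\operatorname{Im}w_i$. For a fixed index, the class is determined by the signs of $O(NL)$ real polynomials of degree at most $2je$ in $2n$ variables. So there are at most $N\,(O(jeNL))^{2n}$ classes.

Choose the $\xi_{li}$ independently and uniformly in the unit disc. For one representative $w$ of a class, the probability that $\|\xi w\|\leq3N/L$ is at most $(3N/L)^{2n+2}$. For suitable $L$ as in (3.1.2.1), there is a choice of $\xi$ avoiding all these events. Within a class, $\xi w$ differs from its value at the representative by at most $2N/L$. This proves (3.1.2.1).

Thus $|Q|\leq\gamma\|t\|$, where $\gamma=NL(1-\delta)^j$. The map $[v]$ has $n$-dimensional image, and the closure of this image misses the centre of the projection to $[t]$. Hence $[t:Q]$ has image dense in a hypersurface of $\mathbb P^{n+1}$, of degree $D\leq(je)^n$. The inequality $|Q|\leq\gamma\|t\|$ holds on this whole hypersurface. Its equation is therefore
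$$Q^D+\sum_{i=1}^Da_i(t)\,Q^{D-i}=0,$$
where $a_i$ is homogeneous of degree $i$, and $|a_i|\leq(D\gamma)^i$ on the unit polydisc.

By Cauchy's estimates, expanding $a_i$ in the $v_l$ gives coefficients of total absolute value at most $((n+1)ND\gamma)^i$. Since $\log((n+1)N^2DL)=O(n^2\log(2nje))$, some $j\leq(2ne/\delta)^{O(1)}$ makes $(n+1)ND\gamma\leq\frac13$. Take $k=jD$. ∎

### 3.2 Sectors

**3.2.1.** We apply Lemma 3.1.2 twice, to polynomial maps whose image avoids a sector around the positive orthant.

**3.2.2. Theorem.** *Let $z_1,\dots,z_M\in\mathbb R[x]$ be non-zero, of degree at most $e\geq1$. Suppose that wherever none of them vanishes on $\mathbb C^n$, some $z_i$ has $|\arg z_i|\geq\vartheta$. Then there is a non-zero polynomial $H$ with non-negative real coefficients, of degree $(2nMe)^{O(n^3)}$, such that $H(z_1,\dots,z_M)=0$.*

*Proof.* **Step 1.** For $p\in\mathbb R_{>0}^M$, put $w_i=z_i/p_i$. If $|\arg w_i|\geq\vartheta$, then $|1+w_i|\leq2\cos(\vartheta/2)\max(1,|w_i|)$. So Lemma 3.1.2 applies to
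$$q=\frac{1+\sum w_i}{M+1},\qquad\mathcal K=\{1,w_1,\dots,w_M\},$$
with $1/\delta=O(M)$. It gives a polynomial $P=\sum P_\gamma W^\gamma$ in $M$ variables with
$$P(w)=0,\qquad|P(\mathbf 1)|\geq\tfrac12,\qquad\sum|P_\gamma|\leq\tfrac32 .\tag{3.2.2.1}$$
Its degree is at most a number $k_1=(2nMe)^{O(n)}$ independent of $p$.

**Step 2.** Let $m=2Mk_1$ and $A=\{0,\dots,m-1\}^M$. The polynomials $z^\alpha$, for $\alpha\in A$, span a space of dimension $r\leq(Mme+1)^n$. For an $r$-element subset $B\subset A$, let $d_B$ be the absolute value of the determinant of $(z^\alpha)_{\alpha\in B}$ in a fixed basis. Put $\beta_B=\sum_{\alpha\in B}\alpha$, and
$$G(Z)=(Z_1\cdots Z_M)^{rm}\sum_Bd_B\,Z^{-\beta_B}.$$
This is a non-zero polynomial with non-negative coefficients. We claim that
$$|G(z(y))|\leq(1-\delta)\,G(|z_1(y)|,\dots,|z_M(y)|),\qquad\delta=2^{-15}r^{-2}.\tag{3.2.2.2}$$

Suppose that this fails at $y$. By continuity, we may assume that all $p_i=|z_i(y)|$ are positive. Put $w=z/p$ and $\zeta=w(y)$. Choose $B$ at random, with probability proportional to $m_B=d_B\,p^{-\beta_B}$. Then $|\mathbb E\,\zeta^{-\beta_B}|>1-\delta$. So for some $\theta$ of modulus $1$, the quantity $\psi_B=|\zeta^{-\beta_B}-\theta|$ satisfies
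$$\mathbb E\,\psi_B\leq\kappa:=\sqrt{2\delta}=1/(128r).$$

For $a\in A$, write $w^a=\sum_{b\in B}c_{ab}w^b$, and put $R_a=W^a-\sum_b c_{ab}W^b$. If $a\in B$, then $R_a=0$. Otherwise, Cramer's rule gives $|c_{ab}|=m_{B'}/m_B$, where $B'=(B\setminus\{b\})\cup\{a\}$. Since $R_a(\zeta)=0$, we get
$$|R_a(\mathbf 1)|=\Big|\sum_bc_{ab}(\zeta^{b-a}-1)\Big|\leq\sum_b\frac{m_{B'}}{m_B}\,(\psi_B+\psi_{B'}).$$
Each $B'$ arises from at most $r|A|$ triples $(B,a,b)$. Hence
$$\mathbb E\sum_{a,b}\frac{m_{B'}}{m_B}\leq r|A|,\qquad\mathbb E\sum_{a,b}\frac{m_{B'}}{m_B}\,\psi_{B'}\leq r|A|\kappa .$$
By Markov's inequality, we can fix $B$ such that these two sums and $\psi_B$ are each at most four times the bound on their expectation. Then $\sum_a|R_a(\mathbf 1)|\leq20\,r|A|\kappa$.

Now take $P$ from (3.2.2.1). For $a\in\{0,\dots,m-1-k_1\}^M$, we have
$$W^aP=\sum_\gamma P_\gamma R_{a+\gamma}.$$
Indeed, the difference is a linear combination of the $W^b$ with $b\in B$, and it vanishes at $w$. At least half of the elements of $A$ are of this form. Evaluating at $\mathbf 1$ and summing gives $|A|/4\leq30\,r|A|\kappa$. This is false, which proves (3.2.2.2).

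**Step 3.** Apply Lemma 3.1.2 to $q=G(z)$, taking for $\mathcal K$ the set of all $G'(z)$, where the coefficients of $G'$ are bounded in modulus by those of $G$. Its hypothesis is (3.2.2.2). We obtain $G(z)^k=H'(z)$, where the coefficients of $H'$ are bounded in modulus by those of $\frac12G^k$.

Take $H=G^k-\operatorname{Re}H'$, with real parts taken coefficientwise. Since $r=(2nMe)^{O(n^2)}$, the degree of $H$ is as stated. ∎

### 3.3 Certificates

**3.3.1.** Combining the preceding results gives the only input from real geometry, besides the bound on sign vectors, that we need in §4.

**3.3.2. Theorem.** *Let $g_1,\dots,g_s\in\mathbb R[x]$ be non-zero, of degree at most $d$, and nowhere simultaneously positive. Then*
$$\sum_{I\subset\{1,\dots,s\}}\sigma_I\,g_I=0$$
*for sums of squares $\sigma_I\in\mathbb R[x]$, not all zero, of degree $(2^nsd)^{O(n^4)}$.*

*Proof.* By Theorem 2.3.4, the tuple $(g_1,\dots,g_s,p_1^2,\dots,p_M^2)$ satisfies the hypothesis of Theorem 3.2.2. Each term of the resulting relation is a non-zero square times some $g_I$. ∎

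## 4 Isometries

### 4.1 Pfister forms

**4.1.1.** We work over $F=\mathbb R(x)$, and keep track of heights in the theory of Pfister forms
$$\langle\!\langle a_1,\dots,a_k\rangle\!\rangle=\langle1,a_1\rangle\otimes\cdots\otimes\langle1,a_k\rangle,\qquad k\leq2n+2 .$$
The $a_i$ are called the *slots*. A *value* of a form always comes with a vector representing it, and an isometry comes with its matrix.

A construction has *linear loss* if it multiplies heights by at most $2^{\mathrm{poly}(n)}$. This includes linear algebra in dimension $2^{O(n)}$, and is preserved by composing $\mathrm{poly}(n)$ constructions.

**4.1.2. Lemma.** *Let $\phi$ be diagonal. An isometry $\phi\perp q\cong\phi\perp q'$ of size $r$ and height $h$ gives an isometry $q\cong q'$ of height $(2r)^{O(1)}h$.*

*Proof.* Write the isometry as $\left(\begin{smallmatrix}A&B\\C&D\end{smallmatrix}\right)$. Choose a diagonal matrix $E$ with entries $\pm1$ such that $E-A$ is invertible. This is possible because the determinant is a non-zero multi-affine polynomial in the diagonal entries. For $u=(E-A)^{-1}Bv$, the image of $(u,v)$ is $(Eu,Cu+Dv)$. Since $\phi(Eu)=\phi(u)$, the matrix $D+C(E-A)^{-1}B$ is the required isometry. ∎

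**4.1.3. Lemma.** *Let $\rho$ be a Pfister form. The following hold with linear loss.*

1. *If $c\neq0$ is a value of $\rho$, then $c\rho\cong\rho$. In particular, products and quotients of non-zero values are values.*
2. *An isotropic vector of $\rho\otimes\langle1,-w\rangle$ exhibits $w$ as a value of $\rho$.*
3. *Let $\rho=\langle\!\langle a_1,\dots,a_k\rangle\!\rangle$ and $b=\sum_{l>j}a_lu_l\neq0$, where $u_l$ is a value of $\langle\!\langle a_1,\dots,a_{l-1}\rangle\!\rangle$. Then $\rho\cong\langle\!\langle a_1,\dots,a_j,b,c_{j+2},\dots,c_k\rangle\!\rangle$ for some $c_i$.*

*Proof.* (1) Write $\rho=\rho_1\otimes\langle1,a\rangle$ and $c=u+av$, with $u,v$ values of $\rho_1$. If $uv\neq0$, then induction gives
$$\rho\cong\rho_1\otimes\langle u,av\rangle\cong\rho_1\otimes\langle c,cauv\rangle\cong c\rho .$$
If $u=0$ or $v=0$, we use the inductive isometry for the other term. The two inductive calls are independent of each other, so each of the $k$ levels multiplies heights by $2^{O(n)}$.

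(2) We have $\rho(u)=w\rho(v)$ with $(u,v)\neq0$. If $\rho(v)\neq0$, use (1). Otherwise $\rho$ is isotropic, and represents $w$ on a hyperbolic plane.

(3) Keep a minimal set of summands with sum $b$, so that no partial sum vanishes. For these indices $l$, in decreasing order, replace the slot $a_l$ by $a_lu_l$. This is allowed by (1), because $u_l$ is a value of the Pfister form on the other slots. Then merge these slots using $\langle\!\langle u,v\rangle\!\rangle\cong\langle\!\langle u+v,uv\rangle\!\rangle$. ∎

**4.1.4. The Tsen–Lang theorem.** A diagonal form in more than $2^n$ variables over $\mathbb C(x)$ has an isotropic vector, with linear loss. Indeed, keep $2^n+1$ variables, and make the coefficients polynomials of degree at most $h$. A vector of polynomials of degree at most $m$ has $(2^n+1)\binom{m+n}n$ coefficients. Isotropy imposes at most $(2+h/m)^n\binom{m+n}n$ homogeneous equations on them. For $m=n2^nh$, there are more unknowns than equations.

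**4.1.5. Lemma.** *Let $\rho$ be a Pfister form with $k\geq n$ slots. A sum of two values of $\rho$ is a value, with linear loss. Hence a sum of $N$ values is a value, with heights multiplied by $(2N)^{\mathrm{poly}(n)}$.*

*Proof.* We first show that $\psi\otimes\langle1,-t\rangle$ is isotropic, for any $k$-fold Pfister form $\psi$ and any $t=1+y^2$ with $y\in F$. Put $\beta=y+\sqrt{-1}$. Applying §4.1.4 to $\psi\perp\langle-\beta\rangle$ gives a non-zero vector $u+\beta v$, with $u,v$ defined over $F$, on which $\psi$ takes the value $0$ or $\beta$. Since $\beta^2=2y\beta-t$, comparing coefficients of $1$ gives $\psi(u)=t\psi(v)$.

By Lemma 4.1.3 (1), it suffices to treat a non-zero sum $w$ of $1$ and a value of $\rho$. Write $w=t+c$, where $t=1+y^2$, and $c$ is a value of the complement of $\langle1\rangle$ in $\rho$. If $c=0$, take $\psi=\rho$. Otherwise, Lemma 4.1.3 (3) gives $\rho\cong\langle\!\langle c,c_2,\dots,c_k\rangle\!\rangle$, and
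$$\rho\otimes\langle1,-w\rangle\cong\langle\!\langle-cw,c_2,\dots,c_k\rangle\!\rangle\otimes\langle1,-t\rangle .$$
In both cases, Lemma 4.1.3 (2) finishes the proof. For $N$ summands, add them along a binary tree of depth $\lceil\log_2N\rceil$. ∎

**4.1.6. Sums of values.** If $k\geq n+1$, then Lemma 4.1.3 (3) remains true, with linear loss, when each $u_l$ is only a sum of $2^{n+1}$ values of $\langle\!\langle a_1,\dots,a_{l-1}\rangle\!\rangle$. In its proof, we apply Lemma 4.1.5 to the Pfister form on the other $k-1$ slots.

### 4.2 The local–global principle

**4.2.1.** For a Pfister form $\tau$, let $B(\tau)\subset\mathbb R^n$ be the set where all its slots are positive. We consider this set up to measure zero, so it depends only on the isometry class of $\tau$. We show that $n$ slots suffice to describe any such set, and that the set determines a form with $n+1$ slots.

**4.2.2. Lemma.** *Given $a_1,\dots,a_m\in F^\times$ of height at most $h\geq1$, there is an $n$-fold Pfister form $\rho$, of height $(2m)^{\mathrm{poly}(n)}h$, with $B(\rho)=\{a_1>0,\dots,a_m>0\}$.*

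*Proof.* We first remove one slot, with linear loss, from a $k$-fold form $\tau$ with $n<k\leq2n$. By §4.1.4, it has an isotropic vector $u+\sqrt{-1}\,v$. Then $u\perp v$, and $\tau(u)=\tau(v)=c$ for some $c$.

If $c=0$, then $B(\tau)$ is empty, and we take all slots to be $-1$. Otherwise, $\tau\cong c\tau$ contains $\langle1,1\rangle$. By Lemma 4.1.2, the complement of $\langle1\rangle$ in $\tau$ represents $1$. So $\tau\cong\langle\!\langle1,c_2,\dots,c_k\rangle\!\rangle$ by Lemma 4.1.3 (3), and we omit the first slot.

Thus the product of two $n$-fold forms can be replaced by an $n$-fold form with the same set, with linear loss. Start from the forms $\langle\!\langle a_i,1,\dots,1\rangle\!\rangle$, and combine them along a binary tree. ∎

**4.2.3. Lemma.** *Let $\tau$ be an $(n+1)$-fold Pfister form, and let $w\in F^\times$ be positive on $B(\tau)$. If both have height at most $h$, then $w$ is a value of $\tau$ at a vector of height $(2h)^{\mathrm{poly}(n)}$.*

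*Proof.* Multiplying by squares, we may assume that $w$ and the slots $a_i$ are polynomials. Apply Theorem 3.3.2 to $a_1,\dots,a_{n+1},-w$. It gives $u=wv$, where $u$ and $v$ are sums of terms $p^2a_I$ of degree at most $m=(2h)^{\mathrm{poly}(n)}$, and some term is non-zero. A sum of squares of degree at most $m$ needs at most $(m+1)^n$ squares. So by Lemma 4.1.5, both $u$ and $v$ are values of $\tau$ of the required height.

If $v\neq0$, we divide. Otherwise $u=v=0$, so some non-zero term is minus a sum of the others. Then $-1$ is a value, and hence so is $w=\frac14(w+1)^2-\frac14(w-1)^2$. ∎

**4.2.4. Theorem.** *Let $\tau,\tau'$ be $(n+1)$-fold Pfister forms of height at most $h$, with $B(\tau)=B(\tau')$. Then there is an isometry $\tau\cong\tau'$ of height $(2h)^{\mathrm{poly}(n)}$.*

*Proof.* By Lemmas 4.2.3 and 4.1.3 (1), each slot of either form is a similarity factor of the other. With $N=2^{n+1}$, this gives isometries
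$$N\tau\cong\tau\otimes\tau'\cong N\tau'$$
of height $(2h)^{\mathrm{poly}(n)}$. We do not use Lemma 4.2.3 again, and the remaining $n+1$ steps each have linear loss.

Let $a_1,\dots,a_{n+1}$ be the slots of $\tau'$. Suppose that we have found
$$\tau\cong\langle\!\langle a_1,\dots,a_j,c_{j+1},\dots,c_{n+1}\rangle\!\rangle .$$
Cancel $N\langle\!\langle a_1,\dots,a_j\rangle\!\rangle$ from the isometry $N\tau\cong N\tau'$, using Lemma 4.1.2. What remains of $N\tau'$ represents $a_{j+1}$. Hence $a_{j+1}=\sum_{l>j}c_lu_l$, where $u_l$ is a sum of $N$ values of the Pfister form on the slots preceding $c_l$. By §4.1.6, we can make $a_{j+1}$ the next slot. ∎

**4.2.5. Theorem.** *Let $R$ be a real closed field. Let $A,B$ be symmetric $s\times s$ matrices over $R[x_1,\dots,x_n]$ of degree at most $d$, with non-zero determinants. Suppose that they have the same signature at every point of $R^n$ where both are invertible. Then there is a matrix $U$ over $R(x)$, of height at most $(2sd)^{\mathrm{poly}(n)}$, such that*
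$$U^{\mathsf T}(A^{\oplus2^n})\,U=B^{\oplus2^n}.$$

*Proof.* For fixed $n,s,d$, the statement is first-order, so we may take $R=\mathbb R$. Call a number *small* if it is at most $(2sd)^{\mathrm{poly}(n)}$.

Diagonalize $A\cong\langle a_1,\dots,a_s\rangle$ and $B\cong\langle a_{s+1},\dots,a_{2s}\rangle$, with polynomials $a_i$ of degree $(2sd)^{O(1)}$. Put $\tau_i=2^n\langle1,a_i\rangle$, an $(n+1)$-fold Pfister form. By Lemma 4.1.2, it is enough to find an isometry of small height between
$$X=\tau_1\perp\dots\perp\tau_s\qquad\text{and}\qquad Y=\tau_{s+1}\perp\dots\perp\tau_{2s}.$$

A *sign condition* $S$ prescribes strict signs for some of the $a_i$. For each $S$, choose by Lemma 4.2.2 an $n$-fold form $\rho_S$ of small height that describes the corresponding set, and put $\tau_S=2\rho_S$. Theorem 4.2.4 gives the following isometries of small height:

1. $\tau_i\cong\tau_S$, where $S$ is the single condition $a_i>0$.
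2. $\tau_S\cong2^n\mathbb H$, if $S$ is not realized.
3. $\tau_{S_+}\perp\tau_{S_-}\cong\tau_S\perp2^n\mathbb H$, where $S_\pm$ is obtained from $S$ by adding $\pm a_j>0$.

For (3), we use $\tau_{S_\pm}\cong\rho_S\otimes\langle1,\pm a_j\rangle$.

Work in the free abelian group on the symbols $\tau_i$, $\tau_S$, and $\mathbb H$, and regard (1)–(3) as relations. Start from $\tau_i$, and split by the signs of the other $a_j$ in turn, discarding conditions that are not realized. At each stage, at most $(2sd)^{O(n)}$ conditions remain, by the bound on sign vectors. So a small number of relations expresses $\tau_i$, up to a multiple of $\mathbb H$, as the sum of $\tau_S$ over the realized complete sign conditions with $a_i>0$.

By the hypothesis on signatures, each such $\tau_S$ occurs equally often for $X$ and for $Y$. Therefore $X-Y$ is a signed sum of a small number of relations, plus a multiple of $\mathbb H$. This multiple is zero, by comparing dimensions.

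Take the orthogonal sum of the corresponding isometries or their inverses. After permuting coordinates, this is an isometry
$$X\perp\Theta\cong Y\perp\Theta$$
of small size and small height, with $\Theta$ diagonal. One application of Lemma 4.1.2 completes the proof. ∎

## 5 Applications

### 5.1 Sums of squares

**5.1.1.** Comparing a positive semidefinite matrix with the identity gives an effective version of Pfister's theorem [Pf67], and of the matrix form of Artin's theorem due to Gondard and Ribenboim [GR74].

**5.1.2. Corollary.** *Let $B$ be a symmetric $s\times s$ matrix over $R[x]$ of degree at most $d$, with non-zero determinant, which is positive semidefinite on $R^n$. Then*
$$B=\sum_{j=1}^{2^n}U_j^{\mathsf T}U_j$$
*for $s\times s$ matrices $U_j$ over $R(x)$ of height $(2sd)^{\mathrm{poly}(n)}$. In particular, a non-negative polynomial of degree $d$ is a sum of $2^n$ squares of rational functions of height $(2d)^{\mathrm{poly}(n)}$.*

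*Proof.* Apply Theorem 4.2.5 with $A$ the identity, and take the first $s$ columns of $U$. ∎

### 5.2 Fewer copies

**5.2.1.** One might hope for a similar bound with fewer copies, whenever an isometry exists. This fails in three variables.

**5.2.2. Theorem.** *Consider the positive quartics $f\in\mathbb R[x_1,x_2,x_3]$ with $4\langle f\rangle\cong4\langle1\rangle$. The least height of such an isometry is unbounded as $f$ varies.*

*Proof.* Let $\Omega$ be the open set of quartics whose homogenization is positive definite and defines a smooth surface $X_f\subset\mathbb P^3$. Let $\Sigma\subset\Omega$ consist of those $f$ for which the isometry exists. By the norm theorem of Knebusch [Kn73], we have $f\in\Sigma$ if and only if $-1$ is a sum of two squares in $\mathbb R(X_f)$. Benoist [Be18] proved that the surfaces with this property are dense among those without real points. So $\Sigma$ is dense in $\Omega$.

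On the other hand, there is an exact sequence
$$\operatorname{Pic}X_f\to(\operatorname{Pic}X_{f,\mathbb C})^{\operatorname{Gal}(\mathbb C/\mathbb R)}\to\operatorname{Br}\mathbb R\to\operatorname{Br}\mathbb R(X_f).$$
For $f\in\Sigma$, the last map is zero, so $\operatorname{Pic}X_{f,\mathbb C}$ is not generated by $\mathcal O(1)$. By the Noether–Lefschetz theorem, $\Sigma$ has measure zero.

A uniform bound on heights would make $\Sigma$ semialgebraic. But a dense semialgebraic subset of $\Omega$ has non-empty interior, a contradiction. ∎
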